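\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\O{\mathscr O}\def\B{\mathscr B}
\def\D{\mathbf D}\def\hp{\widehat\pi}\def\m{\mathbf m}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}\def\fm{\mathfrak m}\def\fa{\mathfrak a}
\def\Pas{Pa\v{s}k\={u}nas}
\def\mat#1#2#3#4{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Tors}{Tors}

\begin{document}
\title{Invariant norms on supercuspidal representations of $\mathrm{GL}_2(\Q_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, for every $p$ and without any admissibility hypothesis, the unitary completions of a locally algebraic supercuspidal representation of $\mathrm{GL}_2(\Q_p)$ that satisfy Schur's lemma. They are indexed by the points of the projective line of Hodge filtrations, the generic point included. In particular, the irreducible ones are admissible. We also determine the closed subrepresentations of the universal completion and the morphisms between them.
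\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
We classify the invariant norms on a locally algebraic representation of $G:=\mathrm{GL}_2(\Q_p)$ with supercuspidal smooth part, assuming only that the completion satisfies Schur's lemma.

Fix a sufficiently large finite extension $L$ of $\Q_p$, an absolutely irreducible $(\varphi,N,\mathrm{Gal}_{\Q_p})$-module $M$ of rank $2$ with coefficients in $L$, and integers $a<b$. Let $\mathrm{LL}(M)$ be the supercuspidal representation attached to $M$, and put
$$\pi:=\mathrm{LL}(M)\otimes\mathrm{Sym}^{b-a-1}\otimes{\det}^a .$$
We assume that its central character $\delta$ is unitary. A \emph{completion} of $\pi$ is its completion for a $G$-invariant norm. According to a principle of Breuil \cite{Br2}, the choice of such a norm should reflect the choice of a Hodge filtration on $M$.

The Hodge filtrations form a projective line $P$ over $L$. To a closed point $x\in P$, with residue field $L_x$, the $p$-adic local Langlands correspondence attaches an irreducible admissible completion $\Pi_x$, with $\End_G\Pi_x=L_x$. There are no other irreducible admissible completions \cite{Co,CDP}. But admissibility is not automatic: the universal completion $\hp$ is not admissible \cite{Em}, although $\End_G\hp=L$. Our main result is that $\hp$ is the only such example.

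\begin{theo}\label{A}
Let $\Pi$ be a completion of $\pi$ such that $\End_G\Pi$ is a division algebra of finite dimension over $L$. Then $\Pi=\hp$, or $\Pi=\Pi_x$ for a closed point $x\in P$.

In particular, a topologically irreducible unitary Banach representation of $G$ containing $\pi$ is admissible if and only if its endomorphism algebra is finite-dimensional.
\end{theo}

To prove this we need the structure of $\hp$. An effective divisor $\Delta=\sum n_xx$ on $P$ defines a closed subrepresentation $N_\Delta\subset\hp$, such that the Jordan--H\"older factors of $\hp/N_\Delta$ are the $\Pi_x$ with multiplicities $n_x$ (\S\,\ref{quot}).

\begin{theo}\label{B}
{\rm(i)} The map $\Delta\mapsto N_\Delta$ is a bijection from the effective divisors on $P$ onto the non-zero closed subrepresentations of $\hp$. Thus the proper quotients of $\hp$ are admissible of finite length, and $\hp$ has no irreducible closed subrepresentation.

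{\rm(ii)} We have $\dim_L\Hom_G(N_\Delta,N_{\Delta'})=\max(0,1+\deg\Delta-\deg\Delta')$, and $N_\Delta\cong N_{\Delta'}$ if and only if $\deg\Delta=\deg\Delta'$.
\end{theo}

Theorem \ref{B} is proved in \S\S\,\ref{sub} and \ref{RR}, and Theorem \ref{A} in \S\,\ref{norms}. There are three ingredients:

$\bullet$ Completion along the blocks of \Pas. It is exact, and turns $\hp$ into a module over a Kisin ring \cite{CDN}. This describes $\hp$ one block at a time.

$\bullet$ A duality, which relates the blocks to one another by providing orthogonal complements. With the vanishing of an $H^1$, it gives a Riemann--Roch formula and a field of ``meromorphic endomorphisms'' of $\hp$.

$\bullet$ Estimates, uniform in the block, showing that some of these meromorphic endomorphisms become bounded for a norm which is not the universal one.

\begin{rema}
(i) Schur's lemma for irreducible admissible representations is due to Dospinescu and Schraen \cite{DS}; the last assertion of Theorem \ref{A} is a converse. The quotients of $\hp$ that are admissible of finite length, and the equality $\End_G\hp=L$, were obtained by Colmez, Dospinescu and Nizio\l\ \cite{CDN}.

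(ii) The categorical form of the correspondence predicts that $\hp$ behaves like a line bundle on $P$; see \cite{EGH} and \cite[rem.\,5.1]{CDN}. Dotto, Emerton and Gee \cite{DEG1,DEG2} have constructed this correspondence for $p\geq5$. We do not use it. We also recall an announcement by Y.~Pei deducing from it that proper quotients of $\hp$ have finite length. We have not been able to consult that work, and claim no priority for the part of Theorem \ref{B} it may cover. We know of no earlier form of Theorem \ref{A}, which concerns arbitrary lattices rather than finitely generated ones.

(iii) Our duality is a torsion version of that of Bernstein and Schneider--Stuhler \cite{SS}. Related constructions are Colmez's contragredient \cite[chap.\,IV]{Co} and the duality of \cite{EGH}.

(iv) For irreducible principal series, the universal completion is already admissible (see \cite{BB,CDP}). We do not treat twists of the Steinberg representation, nor Banach representations without locally algebraic vectors.
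\end{rema}

\subsection*{Notation}
We write:

$\bullet$ $\O$, $\varpi$, $k$ for the integers, a uniformizer and the residue field of $L$;

$\bullet$ $Z$ for the centre of $G$, and $K:=\mathrm{GL}_2(\Z_p)$;

$\bullet$ $I(W)$ for the compact induction of $W$ from $KZ$ to $G$, and $\widehat I(W)$ for its $\varpi$-adic completion (taken on a lattice if $W$ is an $L$-vector space).

All representations have central character $\delta$. A \emph{torsion representation} is a smooth $p$-power torsion $\O[G]$-module. Banach representations are unitary, and a \emph{lattice} is an open bounded $G$-stable $\O$-submodule.

\section{Representations of finite type}

\subsection{Torsion representations}
Let $W$ be a \emph{weight}, i.e.\ an irreducible smooth $k[KZ]$-module; there are finitely many. By Barthel--Livn\'e \cite{BL} and Breuil \cite{Br1}, we have $\End_GI(W)=k[T]$, every non-zero $Q\in k[T]$ is injective with cokernel of finite length, and every non-zero subrepresentation contains some $Q\cdot I(W)$ with $Q\ne0$.

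A finitely generated torsion representation $X$ is therefore a successive extension of representations of finite length and of $I(W)$'s with $W$ a weight. In particular it is noetherian, as observed in \cite{DEG1}. Let $\rk X$ be the number of $I(W)$'s that occur. This is the length of $X$ modulo representations of finite length, so it is additive. The Grothendieck group $\mathscr K$ of this quotient category is finitely generated.

\subsection{Blocks}
We use the following results of \Pas\ \cite{Pa} and \Pas--Tung \cite{PT}, in the form given in \cite[\S\S\,1--2]{CDN}. The torsion representations of finite length decompose into categories $\Tors_\B$ indexed by the blocks $\B$, which are finite sets of irreducibles. Let $J_\B$ be the sum of the injective envelopes of the elements of $\B$ among locally finite representations, and put $E_\B:=\End_GJ_\B$.

$\bullet$ $J_\B$ is injective among all torsion representations.

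$\bullet$ $E_\B$ is finite over its centre $Z_\B$. This is a complete noetherian local ring with finite residue field, and it is the centre of $\Tors_\B$. The part of $J_\B$ killed by its maximal ideal has finite length.

$\bullet$ $Z_\B[1/p]$ is the generic fibre of the deformation ring, with fixed determinant, of the pseudocharacter attached to $\B$.

For $X$ finitely generated, let $m_\B(X)$ be the Pontryagin dual of $\Hom_G(X,J_\B)$. This $E_\B$-module encodes the $\B$-adic completion of \cite[\S\,2]{CDN}. We extend $m_\B$ to all torsion representations by direct limits.

\begin{lemm}\label{mB}
{\rm(i)} The functor $m_\B$ is exact, and takes finitely generated representations to finitely generated $Z_\B$-modules. If $m_\B(X)=0$ for all $\B$, then $X=0$.

{\rm(ii)} It is an equivalence from $\Tors_\B$ to finite $E_\B$-modules. For $X$ finitely generated, the finite quotients of $m_\B(X)$ correspond to the quotients of $X$ in $\Tors_\B$.

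{\rm(iii)} If $W$ is finite, $m_\B(I(W))$ has no non-zero finite $Z_\B$-submodule.
\end{lemm}
\begin{proof}
Exactness follows from injectivity, and finite generation from the topological Nakayama lemma (cf.\ \cite[cor.\,2.3, 2.4]{CDN}). A non-zero finitely generated representation has an irreducible quotient, which gives the rest of (i). Part (ii) is Gabriel's theory, together with the fact that a map $X\to J_\B$ has image of finite length.

In (iii) we may assume that $W$ is a weight. Every non-zero $Q\in k[T]$ is injective, hence bijective, on the largest finite submodule. But $\bigcap_QQ\cdot m_\B(I(W))=0$, since each map $I(W)\to J_\B$ is killed by some $Q$.
\end{proof}

\subsection{Banach representations}
A Banach representation $\Pi$ is \emph{of finite type} if $\Theta/\varpi$ is finitely generated for a lattice $\Theta$. We then put $\rk\Pi:=\rk(\Theta/\varpi)$, which does not depend on $\Theta$. We call $\Pi$ \emph{small} if $\rk\Pi=0$. Small representations are admissible and of finite length.

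\begin{lemm}\label{closed}
A morphism $f:\Pi'\to\Pi$ with target of finite type has closed image. The representations of finite type form an abelian category, stable under closed subrepresentations, on which $\rk$ is additive.
\end{lemm}
\begin{proof}
Choose lattices $\Theta',\Theta$, and let $N$ be the closure of the image. The images of $\varpi^{-n}f(\Theta')\cap\Theta$ in $\Theta/\varpi$ increase, so they are constant from some $n_0$ on. Hence
$$N\cap\Theta\subset\varpi^{-n_0}f(\Theta')+\varpi(N\cap\Theta).$$
By iteration and completeness of $\Theta'$, we get $N\cap\Theta\subset\varpi^{-n_0}f(\Theta')$. The rest follows because $(N\cap\Theta)/\varpi$ embeds in $\Theta/\varpi$ for any closed subrepresentation $N$.
\end{proof}

For $\Pi$ of finite type, put $m_\B(\Theta):=\varprojlim m_\B(\Theta/\varpi^n)$ and $m_\B(\Pi):=m_\B(\Theta)[1/p]$. The module $m_\B(\Theta)$ is $\O$-flat and finitely generated over $Z_\B$, with reductions $m_\B(\Theta/\varpi^n)$. The functors $\Pi\mapsto m_\B(\Pi)$ are exact, and they vanish simultaneously only on $0$.

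Apply Lemma \ref{mB}\,(ii) modulo each $\varpi^n$. We find that small representations with reduction in $\B$ correspond to finite-dimensional $E_\B[1/p]$-modules, and that every finite-dimensional quotient of $m_\B(\Pi)$ comes from a small quotient of $\Pi$.

The \emph{support} of $\Pi$ is the set of maximal ideals of the rings $Z_\B[1/p]$ that lie in the support of $m_\B(\Pi)$. We call $\Pi$ \emph{pure} if no $m_\B(\Pi)$ has a non-zero finite-dimensional $Z_\B[1/p]$-submodule. Equivalently, the localization at each point of the support has infinite length. Purity passes to subrepresentations, and a pure small representation is zero. By Lemma \ref{mB}\,(iii), $\Pi$ is pure if $\Theta/\varpi$ embeds in some $I(W)$ with $W$ finite.

\section{Duality}

\subsection{Torsion representations}
Let $\mathscr S$ be the space of locally constant functions $\phi:G\to L/\O$, compactly supported modulo $Z$, with $\phi(zh)=\delta(z)\phi(h)$. It carries two commuting actions of $G$: right translation, and $(g*\phi)(h)=\delta(\det g)\phi(g^{-1}h)$. They are exchanged by the involution $\phi(h)\mapsto\delta(\det h)\phi(h^{-1})$. Put
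$$\D^iX:=\mathrm{Ext}^i_G(X,\mathscr S),$$
computed among torsion representations for the first action, and equipped with the second.

If $H\supset Z$ is open and compact modulo $Z$, then $\mathscr S|_H$ is a direct sum of copies of the object representing $\Hom_\O(-,L/\O)$, so it is injective. For $W$ finite, we deduce that
$$\D^0I(W)=I(\check W),\qquad \D^iI(W)=0\quad(i>0),$$
where $\check W$ is the dual of $W$ twisted by $\delta\circ\det$. The natural map $I(W)\to\D^0\D^0I(W)$ is an isomorphism. Tensoring any $X$ with the chain complex of the tree gives a resolution of length one by compact inductions from such groups $H$. Hence $\D^i=0$ for $i\ge2$.

\begin{lemm}\label{dualtors}
Let $X$ be finitely generated.

{\rm(i)} $\D^0X$ embeds in some $I(W)$ with $W$ finite, $\rk\D^0X=\rk X$, and $\D^1X$ has finite length.

{\rm(ii)} On representations of finite length, $\D^0=0$ and $\D^1$ is an exact anti-equivalence.

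{\rm(iii)} If $X^{\rm fl}$ is the largest subrepresentation of finite length, then $m_\B(X^{\rm fl})$ is the largest finite submodule of $m_\B(X)$.
\end{lemm}
\begin{proof}
For a weight $W$ and $Q\neq0$, the transpose of $Q$ is a non-zero endomorphism of $I(\check W)$. So $\D^0(I(W)/Q)=0$ and $\D^1(I(W)/Q)$ has finite length. Every irreducible representation is a quotient of some $I(W)/Q$. It follows first that $\D^0$ kills representations of finite length, and then that $\D^1$ is exact on them and preserves finiteness of length. Now (i) follows by d\'evissage, the embedding coming from a surjection $I(\check W)\to X$.

As $\D^2=0$, the functor $\D^1$ vanishes on subrepresentations of the $I(W)$. Thus $\D^0$ is exact on this class, and preserves it by (i). Taking presentations, we see that $X_1=\D^0\D^0X_1$ for every $X_1$ in the class. If $X=I(W)/X_1$ has finite length, dualizing twice gives a natural isomorphism $X\cong\D^1\D^1X$. This proves (ii).

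For (iii) we may assume $X^{\rm fl}=0$. Let $X'$ be the kernel of $X\to\D^0\D^0X$. The restriction map $\D^0X\to\D^0X'$ is zero, so $\D^0X'\subset\D^1(X/X')$ and $\rk X'=0$. Hence $X'=0$, so $X$ embeds in some $I(W)$, and Lemma \ref{mB}\,(iii) applies.
\end{proof}

\subsection{Banach representations}
Let $\Theta$ be a lattice in a representation $\Pi$ of finite type. Put $\D^i_n:=\D^i(\Theta/\varpi^n)$, with transition maps induced by multiplication by $\varpi$. Set $\D^i\Theta:=\varprojlim\D^i_n$ and $\D^i\Pi:=(\D^i\Theta)[1/p]$. Thus $\D^0\Pi$ is the space of morphisms from $\Pi$ to the continuous functions on $G$ tending to $0$ at infinity modulo $Z$. Exchanging the two actions gives
\begin{equation}\label{sym}
\Hom_G(\Pi',\D^0\Pi)=\Hom_G(\Pi,\D^0\Pi').
\end{equation}

\begin{prop}\label{dualban}
The representation $\D^0\Pi$ is of finite type and pure, with $\rk\D^0\Pi=\rk\Pi$, and $\D^1\Pi$ is small. An exact sequence $0\to\Pi'\to\Pi\to\Pi''\to0$ gives an exact sequence
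$$0\to\D^0\Pi''\to\D^0\Pi\to\D^0\Pi'\to\D^1\Pi''\to\D^1\Pi\to\D^1\Pi'\to0 .$$
\end{prop}
\begin{proof}
Since $\D^2=0$, we have $\D^1_n/\varpi^j=\D^1_j$ for $j\le n$. So $\D^1\Theta$ is $\varpi$-adically complete with reduction of finite length. Its torsion is bounded, as the images of the $(\D^1\Theta)[\varpi^n]$ in $\D^1_1$ stabilize. Hence $\D^1\Pi$ is small.

The length $\ell_n$ of $\D^1_n$ is non-decreasing in $n$. By the exact sequence
$$\D^0_n\to\D^0_j\to\D^1_{n-j}\to\D^1_n\to\D^1_j\to0,$$
the cokernel of the first map has length $\ell_{n-j}+\ell_j-\ell_n\le\ell_j$. So $(\D^0_n)_n$ is a Mittag-Leffler system, and $(\D^0\Theta)/\varpi$ is a subrepresentation of finite colength in $\D^0_1$. Lemma \ref{dualtors}\,(i) now gives the assertions on $\D^0\Pi$. Finally, the six-term sequences modulo $\varpi^n$ pass to the limit, because their $\D^0$-terms are Mittag-Leffler and their $\D^1$-terms have finite length.
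\end{proof}

\subsection{Duality and supports}

\begin{prop}\label{centre}
If $S$ is small, then $\D^1S$ has the same length and the same support as $S$.
\end{prop}
\begin{proof}
By Lemma \ref{dualtors}\,(ii), $\D^1$ is an anti-equivalence on small representations, so it preserves lengths. It also induces an $\O$-algebra automorphism $\tau$ of the centre $\prod_\B Z_\B$, such that $\tau(z)$ acts on $\D^1S$ as the transpose of $z$. We must show that $\tau$ fixes every maximal ideal of every $Z_\B[1/p]$.

Consider the points $y:Z_\B\to L'$, with $L'/L$ finite, given by twists of irreducible crystalline representations with distinct Hodge--Tate weights and Frobenius eigenvalues of ratio different from $1$ and $p^{\pm1}$. They are Zariski dense in $\operatorname{Spec}Z_\B[1/p]$; see \cite{BIP} for a statement valid for all $p$. By Berger and Breuil \cite{BB}, the corresponding small representation $\Pi_y$, on which $Z_\B$ acts through $y$, has a presentation
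$$\widehat I(\sigma')\xrightarrow{\,T-a_p\,}\widehat I(\sigma')\to\Pi_y\to0 .$$
Here $\sigma'$ is a twist of a symmetric power over $L'$, and $T$ is the spherical Hecke operator. The first map is injective, since its kernel is pure of rank $0$.

We have $\check\sigma'\cong\sigma'$, and $T$ is its own transpose, because an unramified irreducible representation is isomorphic to its contragredient twisted by its central character. Hence $\D^1\Pi_y\cong\Pi_y$, compatibly with the action of $L'$. Thus $y\circ\tau=y$. By density, $\tau$ preserves each factor $Z_\B$, and $\tau(z)-z$ is nilpotent in $Z_\B[1/p]$ for every $z$.
\end{proof}

\begin{lemm}\label{supp}
If $H$ is pure, its support is contained in that of $\D^0H$.
\end{lemm}
\begin{proof}
Let $\fm$ be in the support of $H$. By purity, $H$ has a small quotient $S=H/H'$ with support $\{\fm\}$ and length greater than that of $\D^1H$. The exact sequence
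$$0\to\D^0H\to\D^0H'\to\D^1S\to\D^1H$$
and Proposition \ref{centre} show that $\fm$ is in the support of $\D^0H'$. As $\D^0H'$ is pure and $\D^0H'/\D^0H$ is small, $\fm$ is also in the support of $\D^0H$.
\end{proof}

\section{The universal completion}

\subsection{Small quotients}\label{quot}
There is a finite-dimensional locally algebraic representation $\sigma$ of $KZ$ such that $I(\sigma)$ is either $\pi$, or the sum of $\pi$ and its unramified quadratic twist. So $\hp$ is a direct summand of $\widehat I(\sigma)$. It is of finite type and pure. The natural pairing identifies $I(\check\sigma)$ with the contragredient of $I(\sigma)$ twisted by $\delta\circ\det$, and the twisted contragredient of $\pi$ is $\pi$. Therefore
$$\D^0\hp\cong\hp,\qquad\D^1\hp=0 .$$
We fix such an isomorphism. From now on, $\Theta:=\hp\cap\widehat I(\sigma^0)$, where $\sigma^0\subset\sigma$ is a $KZ$-stable lattice. Put $\m_\B:=m_\B(\hp)$. Let $R_\B^+$ be the image of $Z_\B$ in $\End\m_\B$, and put $R_\B:=R_\B^+[1/p]$. The following is contained in \cite[th.\,0.1, prop.\,3.1, rem.\,4.7, \S\,5.2]{CDN}.

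\begin{theo}[Colmez--Dospinescu--Nizio\l]\label{cdn}
{\rm(i)} We have $\End_G\hp=L$.

{\rm(ii)} Each $R_\B$ is a finite product of principal ideal domains of dimension $1$. As $\B$ varies, their maximal ideals $\fm_x$ are indexed by the closed points $x\in P$, and $R_\B/\fm_x=L_x$.

{\rm(iii)} We have $\m_\B/\fm_x=m_\B(\Pi_x)$. The representation $\Pi_x$ is absolutely irreducible over $L_x$, it is the only irreducible small representation with support $\{\fm_x\}$, and $\Hom_G(\pi,\Pi_x)$ is a line over $L_x$.
\end{theo}

We say that $x$ \emph{belongs to} $\B$ if $\fm_x$ is an ideal of $R_\B$. By purity, $\m_\B$ is a projective $R_\B$-module. Burnside's theorem at each $x$ and Nakayama's lemma show that
\begin{equation}\label{burn}
\text{the image of $E_\B[1/p]$ in $\End\m_\B$ is $\End_{R_\B}\m_\B$.}
\end{equation}
For a closed subrepresentation $N\subset\hp$, we thus have $m_\B(N)=\fa_\B(N)\m_\B$ for a unique ideal $\fa_\B(N)$ of $R_\B$. Considering $(N+N')/N'$, we see that $N\subset N'$ if and only if $\fa_\B(N)\subset\fa_\B(N')$ for all $\B$.

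For $\Delta=\sum n_xx\ge0$, let $N_\Delta$ be the subrepresentation whose ideals are the products of the $\fm_x^{n_x}$. It exists because finite-dimensional quotients of $\m_\B$ come from small quotients of $\hp$. The $\hp/N_\Delta$ are exactly the small quotients of $\hp$.

\begin{lemm}\label{test}
{\rm(i)} The module $\m_\B/m_\B(\Theta)$ has no non-zero finite submodule.

{\rm(ii)} Outside any given finite set of blocks, there is a finite set $\mathscr T$ of blocks with the following property: a subrepresentation $X\subset\hp/\Theta$ with $m_\B(X)=0$ for all $\B\in\mathscr T$ is zero.
\end{lemm}
\begin{proof}
As $\hp/\Theta$ embeds in $I(\sigma/\sigma^0)$, (i) follows from Lemma \ref{mB}\,(iii). In particular, a non-zero $X\subset\hp/\Theta$ has no non-zero subrepresentation of finite length, so it has a subquotient $I(W)$ with $W$ a weight. Each such $I(W)$ has infinitely many irreducible quotients, so $m_\B(I(W))\ne0$ for infinitely many $\B$. Choose one of them for each weight.
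\end{proof}

\subsection{Closed subrepresentations}\label{sub}
For a closed subrepresentation $N\subset\hp$, put
$$N^\perp:=\D^0(\hp/N)=\ker(\hp\to\D^0N).$$
By Proposition \ref{dualban}, we have $\rk N^\perp=\rk(\hp/N)$, and $\hp/N^\perp$ embeds in the pure representation $\D^0N$ with small cokernel.

\begin{lemm}\label{aniso}
We have $N\cap N^\perp=0$.
\end{lemm}
\begin{proof}
Put $H:=N\cap N^\perp$. Then $H\subset N^\perp\subset H^\perp$, so there is a map $\hp/H\to\D^0H$ with small cokernel. Suppose that $\fm_x$ is in the support of $H$. Then $\fa_\B(H)$ has non-zero localization at $x$, so the localization of $m_\B(\hp/H)$ has finite length. Hence so does that of $m_\B(\D^0H)$, which is therefore zero by purity. This contradicts Lemma \ref{supp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}\,{\rm(i)}]
Put $N':=N^\perp$ and $N'':=(N')^\perp$. By Lemma \ref{aniso} they intersect trivially, and their ranks add up to $\rk\hp$. So $\hp/(N'\oplus N'')$ is small.

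As $\hp/N'$ and $\hp/N''$ are pure, the ideals $\fa_\B(N')$ and $\fa_\B(N'')$ are generated by idempotents. So is their sum. That sum has finite codimension, so it is $R_\B$. Hence $\hp=N'\oplus N''$.

Since $\End_G\hp=L$, either $N'=0$ or $N'=\hp$. In the first case $\hp/N$ is small, so $N=N_\Delta$ for some $\Delta$. In the second $\rk N=0$, so $N=0$ by purity.
\end{proof}

\section{Meromorphic endomorphisms}

\subsection{A vanishing theorem}

\begin{prop}\label{H1}
If $0\to\hp\to\Pi\to S\to0$ is an exact sequence of Banach representations, then $\Hom_G(\pi,\Pi)\to\Hom_G(\pi,S)$ is surjective.
\end{prop}
\begin{proof}
A bar will denote the image in $\mathrm{PGL}_2(\Q_p)$. By Frobenius reciprocity, it suffices to show that the continuous cohomology group $H^1(\overline K,\sigma^*\otimes\widehat I(\sigma))$ vanishes.

Let $K_n\subset K$ be the group of matrices $h=\mat{\alpha}{\beta}{p^n\gamma}{\eta}$ with $\gamma\in\Z_p$. Let $V_n$ be the lattice $(\sigma^0)^*\otimes\sigma^0$, on which $h$ acts through $h$ on the first factor and through $\mat{\alpha}{p^n\beta}{\gamma}{\eta}$ on the second. By the Cartan decomposition, $(\sigma^0)^*\otimes\widehat I(\sigma^0)$ is the completed direct sum of the $\mathrm{Ind}_{K_n}^KV_n$. The components of a continuous cocycle tend to $0$ uniformly on $K$. By Shapiro's lemma, it is therefore enough to find one power of $p$ that kills all the groups $H^1(\overline K_n,V_n)$. Each of them is finite, by Lazard's comparison theorem \cite{La} and Whitehead's lemma, so we may take $n$ large.

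Let $u=\mat1101$. The smooth factor of $\sigma$ has no $u$-coinvariants, since the smooth factor of $I(\sigma)$ has zero Jacquet module. On the algebraic factor, $u$ is unipotent. So $u-1$ is invertible on $\sigma^*$. As $u$ acts on $V_n$ through $(u,u^{p^n})$, for large $n$ the operator $u-1$ is invertible on $V_n[1/p]$, with inverse of norm at most a constant $C$ independent of $n$.

Let $\xi$ be a cocycle with values in $V_n$. After subtracting the coboundary of a vector of norm at most $C$, we may assume that $\xi$ vanishes on $u^{\Z_p}$. It remains to show that then $\xi=0$.

For $h\in K_n$, the diagonal entries of $h^{-1}uh$ lie in $1+p^n\Z_p$, and its lower left entry lies in $p^{2n}\Z_p$. Hence $h^{-1}uh=u't\bar u$, where $u'\in u^{\Z_p}$, $t$ is diagonal, $\bar u$ is lower unipotent, and both $t$ and $\bar u$ are $p^{n-2}$-th powers of pro-$p$ elements of $K_n$. For such an element $y$,
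$$\xi(y^{p^{n-2}})=(1+y+\dots+y^{p^{n-2}-1})\,\xi(y).$$
The operator on the right has norm at most $\varepsilon_n$, where $\varepsilon_n\to0$ depends only on the rank of $V_n$. Evaluating $\xi$ on $uh=hu't\bar u$ gives $(u-1)\xi(h)=hu'\xi(t\bar u)$. Thus $\sup\|\xi\|\le C\varepsilon_n\sup\|\xi\|$, and $\xi=0$ once $C\varepsilon_n<1$.
\end{proof}

\subsection{Riemann--Roch}\label{RR}
Put $H(\Delta):=\Hom_G(N_\Delta,\hp)$.

\begin{lemm}\label{dim}
We have $\dim H(\Delta)\le1+\deg\Delta$, with equality if $\Delta$ is a closed point.
\end{lemm}
\begin{proof}
By \eqref{sym} and the universal property of $\hp$, we have $H(\Delta)=\Hom_G(\pi,\D^0N_\Delta)$. There is an exact sequence
$$0\to\hp\to\D^0N_\Delta\to\D^1(\hp/N_\Delta)\to0 .$$
By Proposition \ref{centre} and Theorem \ref{cdn}\,(iii), $\D^1\Pi_x\cong\Pi_x$. So the last term has the same Jordan--H\"older factors as $\hp/N_\Delta$. We conclude by Proposition \ref{H1} and Theorem \ref{cdn}\,(i), (iii).
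\end{proof}

By Theorem \ref{B}\,(i) and purity, a non-zero $f\in H(\Delta)$ is an isomorphism onto some $N_{\Delta'}$. Hence
$$F:=\varinjlim_\Delta H(\Delta)$$
is a division algebra. By \eqref{burn}, $f$ acts on $m_\B(N_\Delta)$ as multiplication by an element of the total fraction ring of $R_\B$. So $F$ embeds in the fraction field of each factor of each $R_\B$. In particular $F$ is a field, each $x$ gives a valuation $v_x$ on it, and
\begin{equation}\label{div}
f(N_\Delta)=N_{\Delta+\operatorname{div}f},\qquad\text{where }\operatorname{div}f:=\sum v_x(f)x .
\end{equation}
It follows that $H(\Delta)H(\Delta')\subset H(\Delta+\Delta')$. Fix a rational point $\infty\in P$. Completion at $\infty$ embeds $F$ in $L((t))$, so $L$ is algebraically closed in $F$.

\begin{prop}\label{field}
The field $F$ is a rational function field $L(z)$. The $v_x$ are exactly its normalized valuations trivial on $L$. They are pairwise distinct, and $v_x$ has residue field $L_x$.
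\end{prop}
\begin{proof}
If $f\in H(x)$ and $v_x(f)\ge0$, then $f$ preserves $N_x$ by \eqref{div}. All its powers then lie in $H(x)$, so $f$ is algebraic over $L$, hence constant. Thus every non-constant element of $H(x)$ has a simple pole at $x$ and no other pole. Since $\dim H(x)/L=\deg x$, the $v_x$ are normalized and distinct, and the residue field of $v_x$ is all of $L_x$.

Let $z\in H(\infty)$ be non-constant. If some $f\in H(\Delta)$ did not lie in $L(z)$, the $z^i$ and $z^if$, for $0\le i\le n$, would be $2n+2$ independent elements of $H(\Delta+n\infty)$. For large $n$ this contradicts Lemma \ref{dim}. So $F=L(z)$.

Finally, let $Q\in L[z]$ be irreducible of degree $d$. If no $v_x$ were the $Q$-adic valuation, \eqref{div} would make $Q$ an isomorphism $N_{d\infty}\to\hp$. Then $Q^{-1}$ would lie in $\End_G\hp=L$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}\,{\rm(ii)}]
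By \eqref{div}, $H(\Delta)$ is contained in the Riemann--Roch space of $\Delta$ in $L(z)$. The two are equal when $\Delta$ is a point, by Lemma \ref{dim}. They are equal in general, since in genus $0$ the Riemann--Roch space of a sum of effective divisors is spanned by products. By \eqref{div} again, $\Hom_G(N_\Delta,N_{\Delta'})$ is the Riemann--Roch space of $\Delta-\Delta'$. An element $f$ of it is an isomorphism exactly when $\operatorname{div}f=\Delta'-\Delta$.
\end{proof}

\subsection{Uniformity in the block}
The normalization $\widetilde R_\B$ of $R_\B^+$ is finite over $R_\B^+$ and contained in $R_\B$. So $p^c\widetilde R_\B\subset R_\B^+$ for some $c$, depending on $\B$. The ring $\widetilde R_\B$ is a product of complete normal local domains $A$ of dimension $2$, which we call the \emph{components} of $\B$. Let $e_A$ be the corresponding idempotents.

The letter $\fp$ will denote a minimal prime of $R_\B^+/p$, and $\fq$ a minimal prime of $\widetilde R_\B/p$. Each $\fq$ defines a discrete valuation $\nu_\fq$ on $F$, normalized by $\nu_\fq(p)=1$. The quotient $m_\B(\Theta)/m_\B(\Theta\cap N_\Delta)$ is finite over $\O$, so it vanishes at every $\fp$. It is zero if no point of $\Delta$ belongs to $\B$.

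\begin{lemm}\label{finite}
As $\B$ and $\fq$ vary, the $\nu_\fq$ form a finite set $\Sigma$ of valuations of $F$.
\end{lemm}
\begin{proof}
Let $f\in H(\Delta)$ be non-zero, with $f(\Theta\cap N_\Delta)\subset\Theta$. Such elements generate $F^\times$. The torsion representation
$$X_f:=(\Theta\cap f(N_\Delta))/f(\Theta\cap N_\Delta)$$
is finitely generated, and $m_\B(X_f)_\fp=m_\B(\Theta)_\fp/f\,m_\B(\Theta)_\fp$. The length of this quotient is unchanged if $m_\B(\Theta)$ is replaced by the commensurable module $\widetilde R_\B\,m_\B(\Theta)$. Hence
$$\sum_\fp\operatorname{length}m_\B(X_f)_\fp=\lambda_\B(f),\qquad\lambda_\B:=\sum_\fq c_\fq\nu_\fq,$$
with constants $c_\fq>0$ independent of $f$.

The left side is an additive function of the class of $X_f$ in the finitely generated group $\mathscr K$, and that class does not depend on $\B$. So the homomorphisms $\lambda_\B:F^\times\to\Q$ span a finite-dimensional space. By weak approximation, distinct valuations with $\nu(p)=1$ are linearly independent. As the $c_\fq$ are positive, every $\nu_\fq$ occurs in one of finitely many $\lambda_\B$ spanning that space.
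\end{proof}

\begin{prop}\label{good}
There is an integer $c_0$ such that all but finitely many blocks $\B$ have the following properties:

{\rm(a)} every component of $\B$ has exactly one prime $\fq$;

{\rm(b)} $p^{c_0}\widetilde R_\B\,m_\B(\Theta)\subset m_\B(\Theta)$.
\end{prop}
\begin{proof}
The residue field of $\nu\in\Sigma$ is transcendental over $k$. Indeed, it embeds in the local field $\operatorname{Frac}(A/\fq)$, so it would otherwise be finite. The completion of $F$ at $\nu$ would then be finite over $L$, which is impossible.

By weak approximation, we may choose $g\in F$ which is a unit with transcendental residue at every $\nu\in\Sigma$. Let $C$ be the integral closure of $\O[g]$ in $F$. Discard the finitely many blocks to which a pole of $g$ belongs.

Let $A$ be a component of a remaining block. By normality, $g\in A$, hence $C\subset A$. The maximal ideal of $A$ lies over a closed point $y$ of $\operatorname{Spec}C/p$. No $\fq$ lies over $y$, since $g$ is transcendental modulo $\fq$. So $\widehat C_y\to A$ is a finite map of complete normal local domains of dimension $2$. By Proposition \ref{field}, it is injective on $\overline L$-valued points. Its degree is therefore $1$, and $A=\widehat C_y$.

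Distinct components, of the same block or not, have no point $x$ in common, so they give distinct points $y$. Property (a) holds for $A$ whenever $y$ is a regular point of the reduced curve $(\operatorname{Spec}C/p)_{\rm red}$. This excludes only finitely many blocks.

For (b), choose $\mathscr T$ as in Lemma \ref{test} among the remaining blocks. Choose $c_0$ with $p^{c_0}\widetilde R_\B\subset R_\B^+$ for $\B\in\mathscr T$. Let $h\in C$ have polar divisor $\Delta$, which is supported on the poles of $g$. The image of $p^{c_0}h(\Theta\cap N_\Delta)$ in $\hp/\Theta$ is killed by $m_\B$ for $\B\in\mathscr T$, so it is zero. Hence $p^{c_0}h\,m_\B(\Theta)\subset m_\B(\Theta)$ for \emph{every} remaining block. Since $C$ is dense in $\widetilde R_\B=\prod\widehat C_y$, we obtain (b).
\end{proof}

We call a block \emph{good} if it satisfies (a) and (b).

\section{Invariant norms}\label{norms}

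\subsection{The local modules of a norm}
Let $\Pi$ be as in Theorem \ref{A}, and let $\Pi^0$ be a lattice in it. Let $\Lambda$ be the inverse image of $\Pi^0$ under $\hp\to\Pi$. After rescaling, we may assume $\Theta\subset\Lambda$. Put
$$X:=\hp/\Lambda=\Pi/\Pi^0,\qquad\Theta_n:=\Lambda\cap\varpi^{-n}\Theta,\qquad U_\B:=\bigcup_nm_\B(\Theta_n)\subset\m_\B .$$
Then $m_\B(X)=\m_\B/U_\B$. Since $\Pi^0=\Hom_\O(L/\O,X)$, endomorphisms of $X$ are the same as endomorphisms of $\Pi^0$.

If $f:N\to\hp$ is a morphism of representations of finite type and $\Theta'$ is a lattice in $N$, then Lemma \ref{mB}\,(i), applied to the image of $\Theta'$ in $X$, gives
\begin{equation}\label{crit}
f(\Theta')\subset\Lambda\iff f(m_\B(\Theta'))\subset U_\B\ \text{ for all }\B .
\end{equation}

\begin{prop}\label{locfin}
If $X$ is locally finite, then $\Pi=\Pi_x$ for some $x$.
\end{prop}
\begin{proof}
The centre $\prod Z_\B$ acts on $X$, hence on $\Pi$. By the hypothesis on $\End_G\Pi$, only one block $\B$ occurs in $X$, and $Z_\B[1/p]$ acts on $\Pi$ through its quotient by a maximal ideal $\fm$. Thus $U_{\B'}=\m_{\B'}$ for $\B'\ne\B$, and $\fm\,\m_\B\subset U_\B\ne\m_\B$. So $\fm$ corresponds to a point $x\in P$, and $N_x\subset\Lambda$ by \eqref{crit}.

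The image of $U_\B$ in $m_\B(\Pi_x)$ is a proper submodule over an order in $\End_{L_x}m_\B(\Pi_x)$, so it is bounded. The images of the $m_\B(\Theta_n)$ therefore stabilize. Hence so do the images of the $\Theta_n$ in $\Pi_x$. Thus $\Lambda$ is the inverse image of a lattice in $\Pi_x$.
\end{proof}

\subsection{Bounded and absorbed components}
From now on we assume that $X$ is \emph{not} locally finite. We must prove that $\Lambda$ is bounded.

Let $A$ be a component of a good block $\B$. We call $A$ \emph{bounded} if $(e_AU_\B)_\fp$ is finitely generated over $(R_\B^+)_\fp$ for every $\fp$. We call it \emph{absorbed} if $e_A\m_\B\subset U_\B$.

\begin{lemm}\label{dich}
Every component of a good block is bounded or absorbed.
\end{lemm}
\begin{proof}
Let $\fq$ be the unique minimal prime of $A/p$. Then $A_\fp$ is $A_\fq$ if $\fq$ lies over $\fp$, and is zero otherwise. By \eqref{burn}, the rings $E_\B$ and $A_\fq$ generate an order in the endomorphism algebra of the vector space $(e_A\m_\B)_\fq$. A submodule over such an order is either finitely generated or the whole space.

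Suppose that $A$ is not bounded. Then $A_\fq e_AU_\B$ is the whole space. Choose $c$ with $p^c\widetilde R_\B\subset R_\B^+$. As $p^cAe_AU_\B\subset U_\B$, we get $(e_A\m_\B)_\fp\subset(U_\B)_\fp$ for all $\fp$. Let $\epsilon\in Z_\B$ lift $p^ce_A$. For every finitely generated $Y\subset X$, the module $\epsilon\,m_\B(Y)$ is killed by a power of $p$ and vanishes at all $\fp$, so it is finite.

By Lemma \ref{mB}\,(ii), this module comes from a quotient of $Y$ in $\Tors_\B$. By Lemma \ref{dualtors}\,(iii), it also comes from a subrepresentation of $Y$ in $\Tors_\B$. Hence there is an endomorphism of $Y$, with image in $\Tors_\B$, which induces $\epsilon$ on $m_\B(Y)$. A map with image in $\Tors_\B$ is determined by its effect on $m_\B$. So these endomorphisms glue to an endomorphism of $X$ with locally finite image.

If this endomorphism were non-zero, it would be invertible on $\Pi$, hence surjective on $X$, and $X$ would be locally finite. So it is zero, which means that $e_A\m_\B=\epsilon\,\m_\B\subset U_\B$.
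\end{proof}

\begin{lemm}\label{unif}
There is an integer $c_1$ such that $p^{c_1}e_AU_\B\subset m_\B(\Theta)$ for every bounded component $A$ of every good block $\B$.
\end{lemm}
\begin{proof}
Multiplication by $\varpi$ embeds $\Theta_{n+1}/\Theta_n$ in $\Theta_n/\Theta_{n-1}$. The ranks eventually stabilize, so there is an $n_1$ such that these embeddings have cokernels of finite length for $n>n_1$. They become bijective after applying $m_\B(-)_\fp$. Hence $(U_\B/m_\B(\Theta_{n_1}))_\fp$ is $\varpi$-divisible, for all $\B$ and $\fp$.

If $A$ is bounded, Nakayama's lemma and Proposition \ref{good}\,(b) give
$$(e_AU_\B)_\fp=(e_Am_\B(\Theta_{n_1}))_\fp\subset p^{-c_0-n_1}m_\B(\Theta)_\fp .$$
An element of $\m_\B/m_\B(\Theta)$ that vanishes at every $\fp$ generates a finite submodule, so it is zero by Lemma \ref{test}\,(i). We may therefore take $c_1=c_0+n_1$.
\end{proof}

\begin{lemm}\label{noabs}
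No component of a good block is absorbed.
\end{lemm}
\begin{proof}
Suppose that a component $A_0$ of a good block $\B_0$ is absorbed. Choose a closed point $x$ of $\operatorname{Spec}A_0[1/p]$ and a non-constant $f\in H(x)$. We claim that there is a $c$ such that
\begin{equation}\label{bound}
p^cf\big(U_\B\cap m_\B(N_x)\big)\subset U_\B\quad\text{for all }\B .
\end{equation}

$\bullet$ For a single block $\B\neq\B_0$, we have $f\in R_\B$. So $p^cf\in R^+_\B$ for some $c$, and this element preserves $U_\B$.

$\bullet$ For $\B_0$, the same argument applies to $(1-e_{A_0})f$, while $e_{A_0}f$ maps $m_{\B_0}(N_x)$ into $e_{A_0}\m_{\B_0}\subset U_{\B_0}$.

$\bullet$ It remains to find one $c$ that works for all good $\B\neq\B_0$. Let $\m'_\B\subset U_\B$ be the sum of the $e_A\m_\B$ over the absorbed components; it is stable under $R_\B$. Lemmas \ref{dich} and \ref{unif} give
$$U_\B\subset\m'_\B+p^{-c_1}m_\B(\Theta).$$
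Choose $c_2$ with $p^{c_2}f(\Theta\cap N_x)\subset\Theta$. Then $p^{c_2}f$ preserves $m_\B(\Theta)\subset U_\B$, so $c=c_1+c_2$ works.

This proves \eqref{bound}. By \eqref{crit}, applied to the lattices $\Theta_n\cap N_x$, we get $p^cf(\Lambda\cap N_x)\subset\Lambda$.

Next, $\hp/(N_x+\Lambda)$ is killed by every $m_\B$, because $e_{A_0}\m_{\B_0}$ surjects onto $m_{\B_0}(\Pi_x)$. So $N_x+\Lambda=\hp$, and by rescaling $N_x$ has dense image in $\Pi$. Therefore $f$ induces a continuous endomorphism of $\Pi$.

This endomorphism is killed by a non-zero polynomial $Q$, of degree $d$ say. Then $Q(f)(N_{dx})$ maps to $0$ in $\Pi$. But $f$ is transcendental over $L$, so $Q(f)(N_{dx})=N_\Delta$ for some $\Delta$. Thus $X$ is a quotient of $\hp/(N_\Delta+\Theta)$, which is locally finite. This is a contradiction.
\end{proof}

\subsection{The classification}
\begin{proof}[Proof of Theorem \ref{A}]
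If $X$ is locally finite, then $\Pi=\Pi_x$ by Proposition \ref{locfin}.

Otherwise, every component of every good block is bounded, by Lemmas \ref{dich} and \ref{noabs}. Lemma \ref{unif} then gives $p^{c_1}U_\B\subset m_\B(\Theta)$ for all good $\B$. So the image of $p^{c_1}\Lambda$ in $\hp/\Theta$ is killed by $m_\B$ for all good $\B$, and it vanishes by Lemma \ref{test}\,(ii). Thus $\Theta\subset\Lambda\subset p^{-c_1}\Theta$, and $\Pi=\hp$.

Finally, an irreducible unitary representation containing $\pi$ is a completion of $\pi$, and its non-zero endomorphisms are injective. If its endomorphism algebra is finite-dimensional, that algebra is therefore a division algebra. As $\hp$ is reducible, the representation is one of the $\Pi_x$, and so it is admissible. The converse is Schur's lemma \cite{DS}.
\end{proof}

\end{document}
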